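\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage[british]{babel}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\sym}{\mathsf{sym}}
\newcommand{\nxt}{\mathsf{next}}
\newcommand{\cst}{\mathsf{const}}

\newtheorem{theorem}{Theorem}
\newtheorem{defn}{Definition}[section]
\newtheorem{proposition}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}

\title{Self-Simulation on Hyperbolic Groups\\ and Uniform Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that an infinite hyperbolic group is self-simulable if and only if its boundary is connected and has no local cut point. This settles a case left open in \cite{BSS,BBSS}. It follows from a characterization, in terms of the Cayley graph, of all self-simulable groups with decidable word problem, which also applies to uniform lattices in semisimple Lie groups.
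\end{abstract}

A finitely generated group is \emph{self-simulable} if each of its effective actions is a factor of a subshift of finite type (SFT). On such a group, local rules can enforce whatever an algorithm can check. The groups $\ZZ^d$ do not have this property, and the classical simulation theorems \cite{Hochman,AS,DRS} all need additional dimensions. Barbieri, Sablik and Salo \cite{BSS} discovered that a direct product of two nonamenable groups needs none.

This raises the problem of deciding which groups are self-simulable. As far as we know, all the examples found so far are derived from such products, through subgroups or quasi-isometries. In the other direction, infinite amenable groups and groups with several ends are not self-simulable \cite{BSS}, and Barbieri, Blot, Sablik and Salo \cite{BBSS} gave a geometric obstruction that also excludes surface groups.

Hyperbolic groups contain no product of nonamenable groups, and it has remained open whether any infinite one is self-simulable. Two consequences of self-simulation are known for the one-ended ones: they have strongly aperiodic SFTs \cite{CGR} and an undecidable domino problem \cite{Bartholdi}.

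We determine here exactly which hyperbolic groups are self-simulable (Theorem~\ref{thm:final}). They include the fundamental groups of closed hyperbolic manifolds of dimension at least $3$, and all infinite hyperbolic groups with property~(T). The main step holds for any infinite group with decidable word problem. Such a group is self-simulable if and only if all its effective subshifts are sofic, if and only if it is nonamenable and its Cayley graph can carry messages over any bounded distance at a fixed cost (Theorem~\ref{thm:char}). We also verify this condition for uniform lattices (Theorem~\ref{thm:lattice}).

Our construction loosely resembles the method of Jeandel \cite{Jeandel} for polycyclic groups. He imposes on $G$ the forbidden patterns of a subgroup or of a quotient, superimposes the resulting layers, and argues by induction. We use a sparse geometric copy of $G$ inside $G$. The copy obeys the same forbidden patterns, so it contains a copy of its own, and the induction produces infinitely many layers within a finite alphabet. Rules that simulate themselves are familiar from \cite{Mozes,DRS}, and the use of nonamenability to make room comes from \cite{BSS}.

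\section{Definitions}

All groups are finitely generated. We fix a finite symmetric generating set $S \not\ni 1$ of $G$. The Cayley graph has edges $\{g,gs\}$, its distance is $d$, its closed balls are $B(g,r)$, and $|g| = d(1,g)$.

For a finite set $A$, the group acts on $A^G$ by $(g\cdot x)_h = x_{g^{-1}h}$. An SFT is a subset of $A^G$ defined by finitely many forbidden patterns. A \emph{factor} is the image under a continuous equivariant map, and a subshift is \emph{sofic} if it is a factor of an SFT. After recoding, we may always assume that an SFT only constrains pairs of neighbours, and that a factor map onto a subshift acts letter by letter.

An action of $G$ is \emph{effective} if it is an action by computable homeomorphisms on an effectively closed subset of $\{0,1\}^{\mathbb N}$. When $G$ has decidable word problem, a subshift is \emph{effective} if it is defined by a recursively enumerable set of forbidden patterns. It is then conjugate to an effective action.

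A \emph{bounded matching} is an involution $\sigma$ of the set $G$, possibly with fixed points, such that $\sup_g d(g,\sigma(g)) < \infty$. The next definition measures what it costs to check that matched vertices hold the same message. It is a nondeterministic protocol in the spirit of \cite{GJ}.

\begin{defn}\label{def:channel}
A \emph{channel of width $C$} for $\sigma$ consists of integers $N \geq 1$ and $r\geq 0$, and of relations $R_{g,s} \subseteq \Sigma^C \times \Sigma^C$ for $g \in G$, $s \in S$, where $\Sigma = \{0,1\}^N$. We say that $y = (y^1,\dots,y^C) \in (\Sigma^C)^G$ is \emph{valid at $g$} if $(y_g,y_{gs}) \in R_{g,s}$ for all $s$, and we require:
\begin{itemize}
\item[(i)] every $x \in \Sigma^G$ with $x \circ \sigma = x$ equals $y^1$ for some $y$ that is valid everywhere;
\item[(ii)] for every $g$, if $y$ is valid at all points of $B(g,r)$, then $y^1_g = y^1_{\sigma(g)}$.
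\end{itemize}
The group $G$ is \emph{broadband} if there is a $C$ such that every bounded matching has a channel of width $C$.
\end{defn}

The relations may depend on $g$ in any way, and $N$ and $r$ may depend on $\sigma$. No computability is involved.

We will use two known results from symbolic dynamics.

\begin{theorem}\label{thm:known}
\leavevmode
\begin{itemize}
\item[(1)] Let $G$ be nonamenable and let $X$ be an effective action of $G$. Extend it to $G \times \ZZ$ by letting $\ZZ$ act trivially. Then $X$ is a factor of an SFT on $G \times \ZZ$ \cite[Theorem 1.3]{BSS2}.
\item[(2)] An infinite amenable group with decidable word problem has an effective subshift that is not sofic \cite{ABS}.
\end{itemize}
\end{theorem}

We also need some geometry.

\begin{theorem}\label{thm:geom}
\leavevmode
\begin{itemize}
\item[(1)] If $G$ is nonamenable and $J$ is a finite set, there is an injection $h : G \times J \to G$ with $\sup_{g,j} d(g,h(g,j)) < \infty$ \cite[Chapter 4]{CC}.
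\item[(2)] Two quasi-isometric nonamenable groups are related by a bi-Lipschitz bijection \cite{Whyte}.
\item[(3)] Let $G$ be an infinite hyperbolic group whose boundary is connected and has no local cut point, and let $\rho$ be a visual metric on $\partial G$. There is an $L \geq 1$ with the following two properties. Any $x,y \in \partial G$ are joined by a path of diameter at most $L\rho(x,y)$ \cite{BK}. Any two points at the same distance $u>0$ from a point $p$ are joined by a path in $\{z : u/L \leq \rho(p,z) \leq Lu\}$ \cite{Mackay}.
\item[(4)] If the boundary of an infinite hyperbolic group is disconnected or has a local cut point, then a subgroup of finite index splits nontrivially over a finite or virtually $\ZZ$ subgroup. This combines the theorems of Stallings, of Bowditch \cite{Bowditch} and of Swarup with the convergence group theorem; see \cite{KB}.
\end{itemize}
\end{theorem}

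\section{Building SFTs on $G$ from copies of $G$ inside $G$}

\subsection{Building blocks}

We first check that being broadband depends only on the geometry of the group. In particular it does not depend on $S$.

\begin{proposition}\label{prop:bilip}
If $G$ is broadband and there is a bi-Lipschitz bijection from $G$ to $H$, then $H$ is broadband.
\end{proposition}
\begin{proof}
Identify the two groups as sets. They have the same bounded matchings. Let $B$ be a ball of $H$ centred at $1$, so large that $hB$ contains all $G$-neighbours of $h$, for every $h$.

Take a channel of width $C$ on $G$. On $H$, let each $h$ hold a tuple $(z_h(b))_{b \in B}$ of elements of $\Sigma^C$, with $z_h(1)$ listed first. For each generator $s$ of $H$, require $z_h(b) = z_{hs}(s^{-1}b)$ whenever $b$ and $s^{-1}b$ are in $B$. Following a geodesic from $h$ to $hb$, this forces $z_h(b) = z_{hb}(1)$. Each relation of the original channel can therefore be checked within a single tuple. We obtain a channel of width $C|B|$.
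\end{proof}

Let $A$ be a finite set, $A_0 \subseteq A$, and let $E$ and $E_s$ ($s \in S$) be subsets of $A \times A$. The \emph{stack} defined by these data is the set $W$ of all sequences $(w^k)_{k \geq 0}$ in $A^G$ such that
\[
w^0_g \in A_0, \qquad (w^k_g,w^k_{gs}) \in E_s, \qquad (w^k_g,w^{k+1}_g) \in E
\]
for all $g,s,k$. The group acts on all the layers $w^k$ at once.

\begin{proposition}\label{prop:stack}
If $G$ is nonamenable and broadband, then every stack is a factor of an SFT on $G$.
\end{proposition}

We will place a programmable circuit at each vertex, and program these circuits to contain a copy of themselves. The order of the choices matters. The shape of the circuit is fixed first, then the position of the copy, and the set of values held by the registers last.

\begin{proof}
Let $C$ be as in Definition~\ref{def:channel}, and put $M = 4(2C+3)$.

\medskip
\emph{Step 1: the circuit.} Each vertex has the following \emph{registers}:
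\begin{itemize}
\item a register $\sym$;
\item $2C+3$ registers called \emph{ports}: $\nxt$, $\cst$ and $p_0,\dots,p_{2C}$;
\item registers $y^{m,1},\dots,y^{m,C}$ for each $m \in \{1,\dots,M\}$;
\item a register $t_\tau$ for each gate $\tau$ of the first three kinds below.
\end{itemize}
We write $(g,i)$ for the register $i$ of the vertex $g$. A \emph{gate} is a list of $2C+1$ registers, numbered from $0$: a \emph{control} followed by $2C$ \emph{inputs}. When we name only two inputs, the second is repeated to fill the list. The gates at $g$ are:
\begin{itemize}
\item the \emph{symbol gates}: one with inputs $(g,\sym),(g,\nxt)$, and for each $s \in S$ one with inputs $(g,\sym),(gs,\sym)$;
\item for each $m$ and $s$, a \emph{channel gate}, whose inputs are $(g,y^{m,1}),\dots,(g,y^{m,C})$ followed by $(gs,y^{m,1}),\dots,(gs,y^{m,C})$;
\item for each $m$ and each port $\pi$, a \emph{link gate} with inputs $(g,y^{m,1}),(g,\pi)$;
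\item the \emph{spare gate}, which is the list $(g,p_0),\dots,(g,p_{2C})$.
\end{itemize}
A gate $\tau$ of the first three kinds has control $(g,t_\tau)$. Let $I$ and $\Gamma$ be the finite sets of names of registers and of gates. Let $I_0 \subseteq I$ consist of $\cst$ and all the $t_\tau$.

\medskip
\emph{Step 2: the copy.} By Theorem~\ref{thm:geom}(1), choose an injection $h : G \times (\Gamma \sqcup I_0) \to G$ with bounded displacement. To each register $(g,i)$ we attach the set $O(g,i)$ of the ports that will hold its copy:
\begin{itemize}
\item $(h(g',\tau),p_j)$, whenever $(g,i)$ is entry $j$ of the gate $\tau$ at $g'$;
\item $(h(g,i),\cst)$, if $i \in I_0$;
\item $(g,\nxt)$, if $i = \sym$.
\end{itemize}
These sets are nonempty and pairwise disjoint, and $O(g,i)$ lies at uniformly bounded distance from $g$. Order each of them, and call \emph{wire} a pair of consecutive ports.

A port belongs to at most two wires, so a vertex meets at most $2(2C+3)$ wires. We can therefore colour the wires with $M$ colours so that wires meeting a common vertex get different colours. Let $\sigma_m$ exchange the vertices at the two ends of each wire of colour $m$, and fix all other vertices. (The two ends may be the same vertex.) This is a bounded matching. Choose a channel of width $C$ for it, with parameters $N_m$, $r_m$ and relations $R^m_{g,s}$.

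\medskip
\emph{Step 3: the values.} Let $D = \{0,1\}^n$, where $n$ is a common multiple of the $N_m$. A relation on $(\{0,1\}^{N_m})^{2C}$ extends to $D^{2C}$ by imposing it on each of the $n/N_m$ blocks separately. Consider the following relations on $D^{2C}$: the full relation; equality, $E$ and the $E_s$, applied to the first two coordinates; and the extensions of all the $R^m_{g,s}$. Their number is bounded independently of $n$. We take $n$ large enough to regard $A$ as a subset of $D$, and to give each of these relations a \emph{name} in $D$. The word $0$, and any word not used as a name, stands for the full relation.

A \emph{state} is a map $u : G \times I \to D$. It \emph{satisfies} a gate if the values of the inputs belong to the relation named by the value of the control.

We now define the program $\theta : G \times I_0 \to D$. The value $\theta(g,t_\tau)$ is the name of:
\begin{itemize}
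\item $E$ or $E_s$, for the corresponding symbol gate;
\item the extension of $R^m_{g,s}$, for the channel gate $(m,s)$;
\item equality, for the link gate $(m,\pi)$, if $(g,\pi)$ belongs to a wire of colour $m$; for the other link gates it is $0$.
\end{itemize}
On the registers $\cst$ we want
\begin{equation}\label{eq:const}
\theta(h(g,i),\cst) = \theta(g,i) \qquad \text{for all } g \in G,\ i \in I_0.
\end{equation}
Starting from a register $(g',\cst)$, apply this rule from left to right as long as possible. If we reach a register $(g,t_\tau)$, we give $(g',\cst)$ the value $\theta(g,t_\tau)$. In all other cases we give it the value $0$. Then \eqref{eq:const} holds.

\medskip
\emph{Step 4: the SFT.} Let $\omega_g$ record the values $\theta(g,\cdot)$ and, for each $i \in I$, the pair $(g^{-1}g',\pi)$, where $(g',\pi)$ is the first port of $O(g,i)$. Then $\omega$ is a configuration over a finite alphabet. Let $\omega'$ be any configuration over this alphabet and let $u$ be a state. Define a state $T_{\omega'}u$ by
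\[
T_{\omega'}u\,(g,i) = u(gb,\pi), \qquad \text{where $(b,\pi)$ is recorded for $i$ in $\omega'_g$.}
\]
Say that $u$ \emph{follows $\omega'$ at $g$} if it satisfies all gates at $g$, and its registers $(g,i)$, $i \in I_0$, have the values recorded in $\omega'_g$.

We claim that there is an $R \geq 1$ such that, for all $u$ and $g$:
\begin{quote}
$(*)$ if $u$ follows $\omega$ at all points of $B(g,R)$, then $T_\omega u$ follows $\omega$ at $g$, and $T_\omega u\,(g,\sym) = u(g,\nxt)$.
\end{quote}
Indeed, by the link gates, the channel gates and property (ii), $u$ has the same value at both ends of every wire far enough inside $B(g,R)$. For $R$ large, $u$ is thus constant on $O(g',i)$ for all $g' \in B(g,1)$ and $i\in I$, with value $T_\omega u\,(g',i)$. So the gate $\tau$ at $g$ has the same entries in $T_\omega u$ as the spare gate at $h(g,\tau)$ has in $u$, and it is satisfied. For $i \in I_0$, equation \eqref{eq:const} gives
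\[
T_\omega u\,(g,i) = u(h(g,i),\cst) = \theta(h(g,i),\cst) = \theta(g,i).
\]
Finally $(g,\nxt) \in O(g,\sym)$. This proves $(*)$.

Let $Z$ be the SFT of all $\omega'$ whose patterns on balls of radius $R$ all appear in $\omega$. The statement $(*)$ involves $\omega$ only on $B(g,R)$. By translation, it holds with any $\omega' \in Z$ in place of $\omega$.

Let $Y$ be the SFT of pairs $(\omega',u)$ such that $\omega' \in Z$, $u$ follows $\omega'$ everywhere, and $u(g,\sym) \in A_0$ for all $g$. Put
\[
\Phi(\omega',u) = \bigl( T_{\omega'}^k u\,(\cdot,\sym) \bigr)_{k \geq 0}.
\]
This map is continuous and equivariant. By $(*)$ and induction, every $T^k_{\omega'}u$ follows $\omega'$ everywhere, and its registers $\nxt$ hold the registers $\sym$ of $T^{k+1}_{\omega'}u$. The symbol gates then show that $\Phi(Y) \subseteq W$.

\medskip
\emph{Step 5: $\Phi$ is onto.} Let $w \in W$. Suppose that a state $v$ satisfies all gates and that $v(\cdot,\sym) = w^{k+1}$. We build a state $u$ as follows.
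\begin{itemize}
\item Put $u(\cdot,\sym) = w^k$ and $u(g,t_\tau) = \theta(g,t_\tau)$.
\item Give all ports of $O(g,i)$ the value $v(g,i)$, and the remaining ports the value $0$.
\item For each $m$, let $x_g$ be the value of the ports of the wire of colour $m$ that meets $g$, or $0$ if there is no such wire. Then $x \circ \sigma_m = x$. Fill the registers $y^{m,1},\dots,y^{m,C}$ by applying property (i) to each block of $x$.
\end{itemize}
The symbol, channel and link gates are satisfied by construction. A spare gate either repeats a gate of $v$ or has control $0$. So $u$ satisfies all gates, and $T_\omega u = v$.

For $\ell \geq 1$, let $v^{\ell,\ell}$ hold $w^\ell$ in the registers $\sym$ and $0$ everywhere else. It satisfies all gates, since all controls are $0$. The construction gives in turn states $v^{\ell,\ell-1},\dots,v^{\ell,0}$. For $k<\ell$ and $i \in I_0$ we have $v^{\ell,k}(h(g,i),\cst) = v^{\ell,k+1}(g,i)$, and the other registers $\cst$ of $v^{\ell,k}$ hold $0$. Comparing with the definition of $\theta$, for each $g$ we get $v^{\ell,0}(g,\cst) = \theta(g,\cst)$ once $\ell$ is large. Any limit point $u$ of the $v^{\ell,0}$ therefore follows $\omega$ everywhere. By continuity of $T_\omega$, we have $(\omega,u)\in Y$ and $\Phi(\omega,u) = w$.
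\end{proof}

\subsection{Applications}

\begin{theorem}\label{thm:char}
Let $G$ be an infinite group with decidable word problem. The following are equivalent:
\begin{itemize}
\item[(a)] $G$ is self-simulable;
\item[(b)] every effective subshift on $G$ is sofic;
\item[(c)] $G$ is nonamenable and broadband.
\end{itemize}
The implication from (c) to (a) holds without any assumption on the word problem.
\end{theorem}
\begin{proof}
Assume (c), and let $X$ be an effective action. By Theorem~\ref{thm:known}(1), it is a factor of an SFT $X'$ on $G \times \ZZ$, which we may take to constrain only pairs of neighbours. Fold a point $x \in X'$ by putting $w^k_g = (x_{(g,k)},x_{(g,-k)})$. This identifies $X'$, as an action of $G$, with a stack in which $A_0$ is the diagonal. Proposition~\ref{prop:stack} gives (a).

Clearly (a) implies (b).

Assume (b). Then $G$ is nonamenable by Theorem~\ref{thm:known}(2). We extract all the channels from a single subshift, a variant of the mirror shifts of \cite{ABS,BBSS}. Take injections $h_0,h_1 : G \to G$ with disjoint images, such that all $g^{-1}h_j(g)$ lie in a finite set $B$. Consider configurations $(\alpha,\beta,\lambda,x)$ over the alphabet $B \times B \times (S \cup \{\#\}) \times \{0,1\}$. The \emph{track} of $g$ is the sequence defined by $g_0 = g\alpha_g$ and $g_{n+1} = g_n\beta_{g_n}$. Let $X$ be defined by the following rule, for all $g$:
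\begin{quote}
if the word read in $\lambda$ along the track of $g$ begins with $s_1\cdots s_n\#$, where $s_j \in S$, then $x_g = x_{gs_1\cdots s_n}$.
\end{quote}
This subshift is effective. It is therefore the letter-by-letter image of an SFT $Y$ that constrains only pairs of neighbours. Encode each letter of $Y$ by $C$ bits, the first of which is the $x$-component of its image.

Let $\sigma$ be a bounded matching. Put $\alpha_g = g^{-1}h_0(g)$ and $\beta_g = g^{-1}h_1(g)$. The track of $g$ is then $(h_1^nh_0(g))_{n \geq 0}$, and all these points are distinct as $g$ and $n$ vary. Define $\lambda$ by writing a shortest word for $g^{-1}\sigma(g)$ at the start of the track of each $g$, and $\#$ everywhere else. Then $(\alpha,\beta,\lambda,x) \in X$ if and only if $x \circ \sigma = x$.

Take $N=1$. Let $R_{g,s}$ be the set of pairs of letters that $Y$ allows along $s$, and whose first letter projects to $(\alpha_g,\beta_g,\lambda_g)$. Property (i) is clear. For (ii), the rule for $g$ involves only a ball $B(g,r_0)$, with $r_0$ independent of $g$. By compactness there is an $r \geq r_0$ such that any configuration obeying the constraints of $Y$ on $B(g,r)$ agrees on $B(g,r_0)$ with a point of $Y$. So (ii) holds. The width $C$ does not depend on $\sigma$, which proves (c).
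\end{proof}

Amenability is a quasi-isometry invariant, so Proposition~\ref{prop:bilip} and Theorem~\ref{thm:geom}(2) give the following. For finitely presented groups it was proved in \cite{BSS}.

\begin{cor}\label{cor:qi}
Among infinite groups with decidable word problem, being self-simulable is a quasi-isometry invariant.
\end{cor}

\section{Self-simulation on hyperbolic groups and uniform lattices}

To find channels, we will move the whole Cayley graph by a bounded distance in such a way that it becomes thinner. The \emph{load} of a family of random paths is the supremum, over the edges $f$ of the Cayley graph, of the expected total number of crossings of $f$ by the paths of the family.

\begin{defn}
A \emph{spreading} of $G$ consists of a probability measure $\mu_g$ on $G$ for each vertex $g$ and, for each edge $e = \{g,g'\}$, a random path $\gamma_e$ whose two ends have laws $\mu_g$ and $\mu_{g'}$. The length of $\gamma_e$ and its distance from $e$ must be uniformly bounded. The load of the spreading is the load of the family $(\gamma_e)$.
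\end{defn}

\begin{proposition}\label{prop:spread}
If $G$ has a spreading of load $\lambda < 1$, then $G$ is broadband.
\end{proposition}
\begin{proof}
For each $g$, choose a geodesic $\eta(g,a)$ from $g$ to each point $a$ in the support of $\mu_g$. The family of random paths $\eta(g,a)$, where $a$ has law $\mu_g$, has some finite load $K_0$.

Let $\sigma$ be a bounded matching. A \emph{routing} is a family of random paths of uniformly bounded length, one joining each pair $\{g,\sigma(g)\}$ with $g \neq \sigma(g)$. Geodesics give a routing of finite load.

Given a routing of load $K$, replace each of its paths $(g_0,\dots,g_\ell)$ by the following random path. Draw $a_0$ according to $\mu_{g_0}$ and follow $\eta(g_0,a_0)$. For $j = 1,\dots,\ell$, follow the random path of the edge $\{g_{j-1},g_j\}$, conditioned to start at $a_{j-1}$, and call $a_j$ its other end. Finally follow $\eta(g_\ell,a_\ell)$ backwards.

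By induction $a_j$ has law $\mu_{g_j}$, so each middle piece has the law of the corresponding $\gamma_e$. The middle pieces thus contribute at most $\lambda K$ to the load. Each vertex belongs to at most one pair, so the first and last pieces contribute at most $K_0$. The new routing has load at most $\lambda K + K_0$. After finitely many repetitions we get a routing of load at most $K_1 = \lceil K_0/(1-\lambda) \rceil + 1$. This number does not depend on $\sigma$.

Let $\ell$ bound the lengths in this routing. For each pair choose a list of $N$ paths, in which a path of probability $p$ appears at most $\lceil Np \rceil$ times. The number of paths of length at most $\ell$ through a given edge is uniformly bounded. So for $N$ large, each edge is crossed at most $(K_1+1)N$ times in total. A visit to a vertex either ends a path or is followed by a crossing. Hence each vertex is visited at most $(C-1)N$ times, where $C = |S|(K_1+1)+2$.

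Assign to each visit of a vertex $g$ its own bit of $(y^2_g,\dots,y^C_g)$. Require that consecutive visits of a path hold the same bit. Require also that, at each of its two ends, the $j$-th path of a pair holds the $j$-th bit of $y^1$. These constraints form a channel of width $C$, with $r = \ell$.
\end{proof}

For hyperbolic groups, the spreading will come from many disjoint paths near the boundary. The fact that the absence of local cut points produces many disjoint arcs is due to Mackay \cite{Mackay}. We only need a qualitative form of it, which we will get from Menger's theorem and the next statement.

\begin{proposition}\label{prop:avoid}
Let $\partial G$, $\rho$ and $L$ be as in Theorem~\ref{thm:geom}(3). For all $m \geq 1$ and $0 < \delta \leq 1$ there is an $\eta > 0$ with the following property. Let $r>0$ and $\rho(x,y) \leq r$. Let $P \subseteq \partial G$ have fewer than $m$ points, each at distance at least $\delta r$ from $x$ and from $y$. Then some path from $x$ to $y$ stays within distance $(L+1)r$ of $x$, and at distance at least $\eta r$ from $P$.
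\end{proposition}
\begin{proof}
Let $t_j = \delta r (10L^2)^{-j}$ and $\eta = \delta(10L^2)^{-m^2}$. For some $j < m^2$, no distance between two points of $P$ lies in $(t_{j+1},t_j]$. Write $t = t_j$ and $t' = t_{j+1} \geq \eta r$. Take a maximal subset $P' \subseteq P$ whose points are at mutual distances greater than $t$. Every point of $P$ is then within distance $t'$ of $P'$.

Let $u = 2Lt'$, so that $Lu = t/5$. The closed balls of radius $Lu$ around the points of $P'$ are disjoint, and contain neither $x$ nor $y$.

Start with a path from $x$ to $y$ of diameter at most $Lr$, and treat each $p \in P'$ in turn. If the path comes within distance $u$ of $p$, the first and last points where it does so are at distance exactly $u$. Replace the part between them by a path in $\{z : u/L \leq \rho(p,z) \leq Lu\}$. This new part does not meet the balls around the other points of $P'$.

The final path is at distance at least $u/L = 2t'$ from $P'$, hence at least $t'$ from $P$. It lies within distance $u + Lu \leq r$ of the original one.
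\end{proof}

\begin{theorem}\label{thm:hyp}
Let $G$ be an infinite hyperbolic group whose boundary is connected and has no local cut point. Then $G$ is self-simulable.
\end{theorem}
\begin{proof}
Such a group is nonelementary, hence nonamenable. By Theorem~\ref{thm:char} and Proposition~\ref{prop:spread}, it suffices to find a spreading of load less than $1$.

Let $\rho$ be a visual metric with parameter $a > 1$, scaled so that $\partial G$ has diameter at least $2$. For each $\xi \in \partial G$ fix a geodesic ray $(\xi(n))_{n \geq 0}$ from $1$ to $\xi$. We use two standard facts (see \cite[Chapter III.H]{BH}).
\begin{itemize}
\item[(H1)] For each $g$ there is a $\xi_g \in \partial G$ such that $d(g,\xi_g(|g|))$ is bounded independently of $g$.
\item[(H2)] For each $K$ there is a $K'$ such that, for all $\xi,\xi',n$: if $\rho(\xi,\xi') \leq Ka^{-n}$ then $d(\xi(n),\xi'(n)) \leq K'$, and if $d(\xi(n),\xi'(n)) \leq K$ then $\rho(\xi,\xi') \leq K'a^{-n}$.
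\end{itemize}
The spreading depends on two integers $m$ and $k$, chosen below. The constants $c_1,\dots,c_4 \geq 1$ depend on neither. By (H2), fix $c_1$ and $c_2$ such that
\begin{align*}
\rho(\xi,\xi') \leq a^{-n} &\implies d(\xi(n),\xi'(n)) \leq c_1,\\
d(\xi(n),\xi'(n)) \leq 2c_1 &\implies \rho(\xi,\xi') \leq c_2a^{-n}.
\end{align*}

As $\partial G$ is connected, for each $g$ there are points $\zeta_{g,1},\dots,\zeta_{g,m}$ with $\rho(\xi_g,\zeta_{g,j}) = ja^{-|g|}/m$. We call them the \emph{terminals} of $g$. Their mutual distances are at least $a^{-|g|}/m$. Let
\[
A_g = \{\zeta_{g,j}(|g|+k) : 1 \leq j \leq m\}.
\]
If $c_2a^{-k} < 1/m$, this set has exactly $m$ elements.

Let $e = \{g,g'\}$ be an edge, with $n = |g| \geq |g'|$. By (H1) and (H2), the point $\xi_g$ and the terminals of $g$ and $g'$ form a set of diameter at most $r = c_3a^{-n}$, for a suitable $c_3$. Let
\[
V_e = \{ v \in G : d(v,\xi(n+k)) \leq c_1 \text{ for some $\xi$ with } \rho(\xi,\xi_g) \leq (L+2)r \}.
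\]
This set contains $A_g$ and $A_{g'}$, and lies in a ball around $g$ whose radius does not depend on $e$.

The sets $V_e$ have bounded overlap. Indeed, suppose that $V_e$ meets $V_{e_1}$, and denote by $g_1,n_1,\xi_1$ the data for $e_1$. Then $d(\xi(n+k),\xi_1(n_1+k)) \leq 2c_1$, so $|n-n_1| \leq 2c_1$. By (H2), $\rho(\xi,\xi_1)$ is at most a constant times $a^{-n}$, and hence so is $\rho(\xi_g,\xi_{g_1})$. By (H1) and (H2), $d(g,g_1)$ is bounded by a constant. None of these constants depends on $m$ or $k$. So there is a $c_4$ such that each vertex lies in at most $c_4$ of the sets $V_e$.

Now choose $m > c_4$. Let $\eta$ be given by Proposition~\ref{prop:avoid} for $m$ and $\delta = 1/(2mc_3)$. Choose $k$ with $c_2a^{-k} < \min(1/m,\eta c_3)$.

We claim that no set $F \subseteq V_e$ of fewer than $m$ vertices meets all paths from $A_g$ to $A_{g'}$ in $V_e$. For each $v \in F$ choose $z_v \in \partial G$ with $d(v,z_v(n+k)) \leq c_1$. The terminals of $g$ are at mutual distances at least $2\delta r$, so each $z_v$ is at distance less than $\delta r$ from at most one of them. The same holds for $g'$. Hence some terminal $x$ of $g$ and some terminal $y$ of $g'$ are at distance at least $\delta r$ from all the $z_v$.

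By Proposition~\ref{prop:avoid}, there is a path from $x$ to $y$ within distance $(L+2)r$ of $\xi_g$, and at distance at least $\eta r > c_2a^{-n-k}$ from all the $z_v$. Take points $x = x_0,\dots,x_q = y$ on it with $\rho(x_j,x_{j+1}) \leq a^{-n-k}$. Join the vertices $x_j(n+k)$ in order by geodesics, and finish with at most one step to $y(|g'|+k)$. This is a path from $A_g$ to $A_{g'}$, and each of its vertices $v$ is within distance $c_1$ of some $x_j(n+k)$. So it lies in $V_e$. It avoids $F$, since $v \in F$ would give $\rho(x_j,z_v) \leq c_2a^{-n-k}$. The claim is proved.

By Menger's theorem, $V_e$ contains $m$ vertex-disjoint simple paths from $A_g$ to $A_{g'}$. Let $\gamma_e$ be one of them, chosen uniformly, and let $\mu_g$ be uniform on $A_g$. This is a spreading of load at most $c_4/m < 1$.
\end{proof}

The criterion does not require negative curvature. In a symmetric space, the spreading is given by a right translation.

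\begin{theorem}\label{thm:lattice}
Let $G$ act properly and cocompactly by isometries on a symmetric space $X$ of noncompact type. If $X$ is not a hyperbolic plane, then $G$ is self-simulable.
\end{theorem}
\begin{proof}
The group $G$ is nonamenable, so again we look for a spreading of load less than $1$. By the Iwasawa decomposition, $X$ is isometric to a solvable Lie group $H = \mathsf{NA}$ with a left-invariant metric. As $X$ is not a hyperbolic plane, $\dim \mathsf N \geq 2$.

Choose $a \in \mathsf A$ such that $\mathrm{Ad}(a^{-1})$ has only eigenvalues greater than $1$ on the Lie algebra of $\mathsf N$. This map is diagonalizable, and is the identity on the Lie algebra of $\mathsf A$. Let $\nu$ be its largest eigenvalue and $\Delta$ its determinant. Since $\dim \mathsf N \geq 2$, we have $\Delta > \nu$.

Below, $c$ denotes constants that do not depend on $k \geq 1$. In the left-invariant trivialization, the differential of $x \mapsto xa^k$ is $\mathrm{Ad}(a^{-k})$. So this map is $c\nu^k$-Lipschitz, its inverse is $c$-Lipschitz, and it multiplies volumes by $\Delta^k$. It moves all points by the same distance.

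Let $f : G \to H$ be a quasi-isometry, with a Borel quasi-inverse $\bar f$. Let $b$ be uniformly distributed in the unit ball of $H$ around the identity, and let $\mu_g$ be the law of $\bar f(f(g)ba^k)$. For an edge $e = \{g,g'\}$, let $\kappa_e : [0,1] \to H$ be the geodesic from $f(g)$ to $f(g')$. Put $q = \lceil \nu^k \rceil$ and
\[
z_{e,j} = \kappa_e(j/q)\,b\,a^k, \qquad 0 \leq j \leq q.
\]
Consecutive points are at distance at most $c$. Let $\gamma_e$ join the vertices $\bar f(z_{e,j})$ in order by geodesics of the Cayley graph. This defines a spreading.

Fix an edge of the Cayley graph. The geodesic starting at $\bar f(z_{e,j})$ crosses it at most once, and only if $z_{e,j}$ lies in a certain ball $U$ of radius $c$. This means that $\kappa_e(j/q)b \in Ua^{-k}$. The set $Ua^{-k}$ has diameter at most $c$, so this can happen for at most $c$ edges $e$. It has volume at most $c\Delta^{-k}$, so for given $e$ and $j$ it happens with probability at most $c\Delta^{-k}$. The load is therefore at most $c(q+1)\Delta^{-k}$, which tends to $0$ as $k$ grows.
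\end{proof}

\section{Groups that split}

It remains to exclude the other hyperbolic groups. This is done by a cut-and-paste argument of the kind used in \cite{ABS,BBSS}, and we claim no novelty for it. We give it in the language of channels.

\begin{proposition}\label{prop:split}
If $G$ splits nontrivially over a finite or virtually $\ZZ$ subgroup, then $G$ is not broadband.
\end{proposition}
\begin{proof}
Let $o$ be a vertex and $\varepsilon$ an edge of the Bass--Serre tree. The stabilizer of $\varepsilon$ has a subgroup $Z = \langle z \rangle$ of finite index, where $z$ is trivial or of infinite order. Call $g \in G$ \emph{left} or \emph{right} according to the side of $\varepsilon$ that contains $go$. The side of $go$ and its distance to $\varepsilon$ depend only on the coset $Zg$. This distance is unbounded on each side, so each side contains infinitely many cosets.

Let $F$ be the set of vertices of $G$ that have a neighbour on the other side. If $g \in F$, then $g^{-1}\varepsilon$ lies on one of the finitely many segments $[o,so]$, $s \in S$. So $F$ is contained in a finite number $c$ of cosets of $Z$.

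Given $C$, let $q = cC+1$. Choose distinct cosets $Zu_1,\dots,Zu_q$ on the left side and $Zv_1,\dots,Zv_q$ on the right side. Let $\sigma$ exchange $z^ju_i$ and $z^jv_i$ for all $i,j$, and fix everything else. This is a bounded matching. Suppose that it has a channel of width $C$, with parameters $N$ and $r$.

Let $Z_\ell = \{z^j : |j| \leq \ell\}$ and $U = Z_\ell\{u_1,\dots,u_q\}$. Let $F'$ be the set of points of $F$ within distance $r+1$ of $U$. Then $|U| = q|Z_\ell|$ and $|F'| \leq c|Z_{\ell+b}|$, with $b$ independent of $\ell$. For $\ell$ large we get $|U| > C|F'|$.

Every element of $\Sigma^U$ extends to a $\sigma$-invariant configuration. By (i) and the pigeonhole principle, there are everywhere valid $y$ and $\tilde y$ that agree on $F'$, with $y^1_u \neq \tilde y^1_u$ for some $u \in U$. The configuration equal to $y$ on the left and to $\tilde y$ on the right is valid at all points of $B(u,r)$. By (ii), $y^1_u = \tilde y^1_{\sigma(u)} = \tilde y^1_u$, a contradiction.
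\end{proof}

\begin{theorem}\label{thm:final}
Let $G$ be an infinite hyperbolic group. The following are equivalent:
\begin{itemize}
\item[(a)] $G$ is self-simulable;
\item[(b)] every effective subshift on $G$ is sofic;
\item[(c)] no subgroup of finite index splits nontrivially over a finite or virtually $\ZZ$ subgroup;
\item[(d)] $\partial G$ is connected and has no local cut point.
\end{itemize}
\end{theorem}
\begin{proof}
Hyperbolic groups have decidable word problem, so (a) and (b) are equivalent by Theorem~\ref{thm:char}. If (a) holds, every subgroup of finite index is self-simulable by Corollary~\ref{cor:qi}, hence broadband, and Proposition~\ref{prop:split} gives (c). Theorem~\ref{thm:geom}(4) shows that (c) implies (d), and Theorem~\ref{thm:hyp} shows that (d) implies (a).
\end{proof}

The boundary of the fundamental group of a closed hyperbolic $n$-manifold is a sphere, which satisfies (d) exactly when $n \geq 3$. In particular the exception in Theorem~\ref{thm:lattice} is necessary. Groups with property (T) satisfy (c), since the property passes to subgroups of finite index and forbids splittings.

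\section{Conclusion}

Proposition~\ref{prop:spread} reduces self-simulation of a nonamenable group to one inequality about paths in its Cayley graph. This also gives a route to aperiodicity. An infinite group with decidable word problem has a nonempty effective subshift on which it acts freely \cite{ABT}, and the group acts freely on any SFT that factors onto it. So every nonamenable group with decidable word problem and a spreading of load less than $1$ has a strongly aperiodic SFT.

Both of our spreadings push the group away from a point, along directions that expand in a controlled way. We do not know how to do this for nonuniform lattices such as $SL_3(\ZZ)$, nor whether every infinite group with property (T) is broadband.

Two questions about Theorem~\ref{thm:char} also remain. The channels built in Proposition~\ref{prop:spread} only forward bits along paths, whereas Definition~\ref{def:channel} allows arbitrary coding, and we do not know whether coding ever helps. We also do not know whether every group that fails to be broadband does so because of small cuts, as in Proposition~\ref{prop:split} and in the obstruction of \cite{BBSS}. Theorem~\ref{thm:final} shows that for hyperbolic groups paths are enough and cuts are the only obstruction.

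\end{document}
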